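# Data-Driven Auction Design: The Sample Complexity of Selling Many Items

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many samples does a seller need to learn an auction whose revenue is within $\epsilon$ of optimal? The answer is known when each bidder has a single private value. For multi-item auctions with $d$ independent values in total, the best general bounds known to us are of order $d/\epsilon^4$ for one buyer and $d/\epsilon^3$ for several bidders. We show that, when welfare is normalized to one, the answer in both cases is $d/\epsilon^2$ up to logarithmic factors. As in earlier work, the learned mechanism is exactly truthful for one buyer and $\epsilon$-truthful in dominant strategies for several. Our seller tests each marginal distribution at every dyadic resolution and maximizes worst-case revenue over the resulting confidence region. The matching lower bound holds for every number of bidders and items.

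## 1. Introduction

Revenue maximization is a basic problem of mechanism design. The classical theory gives the seller the distribution $\mathbb P^*$ of the bidders' values. In practice she has only past observations, and Cole and Roughgarden (2014) asked how many she needs. For bidders with a single private value, Guo et al. (2019) settled this question up to logarithmic factors.

Selling several items is harder. Optimal mechanisms may offer infinitely many lotteries, and raising every value can lower the optimal revenue (Hart and Reny 2015). With arbitrarily correlated values, exponentially many samples are necessary (Dughmi et al. 2014). We therefore make the usual assumption that each of $n$ bidders has $m$ private values and that all $d=nm$ values are independent. From $N$ samples, we seek a mechanism with two properties:

- **(P1)** It is individually rational and truthful, either exactly or up to $\epsilon$.
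- **(P2)** With probability at least $1-\delta$ over the sample, its revenue under $\mathbb P^*$ is within $\epsilon$ of that of the best exactly truthful mechanism, however complex.

Gonczarowski and Weinberg (2021) proved that polynomially many samples suffice, leaving the optimal polynomial undetermined. Guo et al. (2021) improved the bound by showing that any bounded objective over $d$ independent variables, each with $k$ possible values, can be learned from $\tilde O(dk/\epsilon^2)$ samples. To apply this result one rounds the values. Exact truthfulness for one buyer calls for $k\approx\epsilon^{-2}$, and $\epsilon$-truthfulness for several bidders calls for $k\approx\epsilon^{-1}$. Guo et al. remove the factor $k$ for strongly monotone problems, but multi-item revenue is not monotone.

In this paper we remove the factor $k$ without monotonicity and prove that the resulting rate is optimal. Table 1 summarizes the results.

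**Table 1.** Sample complexity when welfare is normalized to one.

| Setting | Truthfulness | Previous bound | Our upper bound | Our lower bound |
|---|---|---|---|---|
| One buyer | Exact | $\tilde O(d/\epsilon^4)$ | $O(d\,\epsilon^{-2}\log^3(2/\epsilon))$ | $\Omega(d/\epsilon^2)$ |
| $n$ bidders | Up to $\epsilon$, in dominant strategies | $\tilde O(d/\epsilon^3)$ | $O(d\,\epsilon^{-2}\log^2(2/\epsilon))$ | $\Omega(d/\epsilon^2)$ |

*The table takes $\delta=0.01$. For general $\delta$, replace $d$ by $d+\log(1/\delta)$ in our upper bounds. The previous bounds combine rounding with Guo et al. (2021).*

Our method comes from robust optimization. Bertsimas, Gupta and Kallus (2018) take the confidence region of a hypothesis test and protect a decision against every distribution in it. For independent coordinates, they assemble the region from tests of the marginals. We apply this idea to revenue, with a test that examines all resolutions at once. At resolution $w$, the test determines the distribution to Hellinger distance about $\sqrt{d/(Nw)}$. We show that the payments of a nearly optimal menu fluctuate by only about $\sqrt w$ at that resolution. The product is $\sqrt{d/N}$ for every $w$, so fine resolutions cost no more than coarse ones.

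Robustness has been used to learn auctions before. Cai and Daskalakis (2017) obtain constant-factor guarantees over Kolmogorov balls. Brustle et al. (2020) make mechanisms robust in the total variation and Prokhorov distances. Guo et al. (2019) optimize against the stochastically smallest distribution in a confidence band, which relies on monotonicity. Teng and Wang (2025) give nearly tight bounds for learning item prices for a unit-demand buyer, whereas our benchmark includes all lotteries.

We also borrow two devices. The first is to discount prices so that small changes in values do not reduce payments. It is usually credited to Nisan; see Balcan et al. (2005), Chawla et al. (2007) and Madarász and Prat (2017). The second is to resample a report within its grid cell, as in Gonczarowski and Weinberg (2021) and Brustle et al. (2020). Our summation over resolutions is a form of chaining.

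Our contributions are as follows:

1. For one buyer, we show that optimality of a menu forces its payments to be regular in mean square. This gives an exactly truthful mechanism from $\tilde O(d/\epsilon^2)$ samples.
2. For several bidders, we construct a resampling step whose revenue gain pays for the statistical error at every resolution. This gives the same rate.
3. We prove an $\Omega(d/\epsilon^2)$ lower bound for all $n$ and $m$. It holds even if the learner may use lotteries and violate truthfulness by $\epsilon$.

Sec. 2 collects background, and Sec. 3 presents the test and the learning schema. Secs. 4 and 5 give the upper bounds, and Sec. 6 gives the lower bound. Sec. 7 treats standard valuation classes, and Sec. 8 concludes. Proofs appear in the appendix.

### 1.1. Notation and Setup

Bidder $i$ has a type $x_i\in[0,1]^m$, and $\|\cdot\|$ is the maximum norm. There is a finite set of outcomes $o$ and there are known valuations $v_i(x_i,o)$. We assume that, for some weights $a_i(o)\ge0$ with $\sum_i a_i(o)\le1$,

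$$
0\le v_i(x_i,o)\le a_i(o),\qquad |v_i(x_i,o)-v_i(y_i,o)|\le a_i(o)\,\|x_i-y_i\|. \tag{1}
$$

One outcome, the null outcome, has all weights zero. We extend $v_i$ and $a_i$ linearly to lotteries over outcomes. A unit-demand buyer satisfies (1), and other standard models do so after rescaling (Sec. 7).

A *mechanism* $M$ is a Borel map from reports $x=(x_1,\dots,x_n)$ to a lottery $q(x)$ and expected payments $p_i(x)\ge0$. We always require individual rationality, $p_i(x)\le v_i(x_i,q(x))$. Hence $R(x)=\sum_i p_i(x)$ lies in $[0,1]$. We write $\operatorname{Rev}(M,\mathbb P)=\mathbb E^{\mathbb P}[R]$.

A mechanism is *$\eta$-truthful* if, for all $i$, $x$ and $y_i$,

$$
v_i(x_i,q(x))-p_i(x)\ \ge\ v_i(x_i,q(y_i,x_{-i}))-p_i(y_i,x_{-i})-\eta .
$$

It is *truthful* if this holds with $\eta=0$. The supremum of $\operatorname{Rev}(M,\mathbb P)$ over truthful mechanisms is $\operatorname{OPT}(\mathbb P)$.

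A *product law* has the form $\mathbb P=\bigotimes_{i,j}\mathbb P_{ij}$, and $\mathbb P_i=\bigotimes_j\mathbb P_{ij}$ is the law of bidder $i$'s type. The seller observes $N$ independent draws from an unknown product law $\mathbb P^*$. The empirical marginals are $\hat{\mathbb P}_{ij}$. Throughout, $\epsilon,\delta\in(0,1)$.

Let $w_k=2^{-k}$. The *level-$k$ cells* of a unit cube are the dyadic cubes of side $w_k$. We assign boundary points so that the cells form nested partitions.

## 2. Background

### 2.1. Menus

For one buyer, a *menu* is a compact set of pairs $(q,p)$, each consisting of a lottery and a nonnegative price, that contains the null outcome at price zero. The buyer chooses a pair maximizing $v(x,q)-p$. Ties go to the highest price and are then broken lexicographically.

Every menu defines a truthful mechanism. Conversely, take the closure of the range of a truthful mechanism and add the null option. This gives a menu with at least the same revenue. Thus $\operatorname{OPT}$ is a supremum over menus.

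For $0<t<1$, the *$t$-discount* of a menu multiplies every price by $1-t$.

### 2.2. Goodness of Fit and the Hellinger Distance

The $G$-test compares an empirical distribution $\hat\pi$ with a hypothesis $\pi$ through the relative entropy $D(\hat\pi\|\pi)$. We calibrate it with the following theorem of Agrawal (2020). If $\hat\pi$ is formed from $N$ independent draws from a law $\pi$ on $r$ symbols, then

$$
\mathbb E\, e^{tD(\hat\pi\|\pi)}\le(1-t/N)^{-(r-1)}\qquad\text{for }0\le t<N. \tag{2}
$$

The Hellinger distance is defined by $H^2(\mathbb P,\mathbb Q)=\int(\sqrt{d\mathbb P}-\sqrt{d\mathbb Q})^2$. It is a metric, it bounds the total variation distance, and it does not increase when one Markov kernel is applied to both laws. Its square is at most the relative entropy and is subadditive over products. We write $H_k$ for the Hellinger distance between the laws induced on level-$k$ cells.

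**Lemma 1.** *Let $f$ be bounded and measurable, and let $H=H(\mathbb P,\mathbb Q)$.*

*a) $|\mathbb E^{\mathbb Q}f-\mathbb E^{\mathbb P}f|\le2H\sqrt{\mathbb E^{\mathbb P}f^2}+H^2\sup|f|$.*

*b) If $f\ge0$, then $\mathbb E^{\mathbb Q}f\le2\,\mathbb E^{\mathbb P}f+2H^2\sup f$.*

*c) Suppose $\mathbb P=\bigotimes_i\mathbb P_i$, $\mathbb Q=\bigotimes_i\mathbb Q_i$ and $0\le f\le1$. Let $f_i(y)=\int f(y,x_{-i})\,d\mathbb P_{-i}$. Then*

$$
\Big|\mathbb E^{\mathbb Q}f-\mathbb E^{\mathbb P}f-\sum_i\big(\mathbb E^{\mathbb Q_i}f_i-\mathbb E^{\mathbb P_i}f_i\big)\Big|\le5\sum_iH^2(\mathbb P_i,\mathbb Q_i).
$$

## 3. Designing Data-Driven Auctions

### 3.1. A Multiscale Test

Fix a finest level $K\ge1$ and set

$$
\rho=\frac{2\,(d+\log(1/\delta))}{N}.
$$

Let $D_k$ denote the relative entropy between the laws induced on level-$k$ cells. We run one pooled $G$-test at each level. The confidence region is

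$$
\mathcal P=\Big\{\text{product laws }\mathbb Q:\ \sum_{i,j}D_k(\hat{\mathbb P}_{ij}\|\mathbb Q_{ij})\le\frac{\rho}{w_k},\quad k=1,\dots,K\Big\}.
$$

It contains the product of the empirical marginals, so it is never empty.

**Theorem 1.** *With probability at least $1-\delta$ over the sample, $\mathbb P^*\in\mathcal P$. Moreover, for every sample and all $\mathbb P,\mathbb Q\in\mathcal P$,*

$$
H_k^2(\mathbb P,\mathbb Q)\le\sum_iH_k^2(\mathbb P_i,\mathbb Q_i)\le\frac{4\rho}{w_k},\qquad k=1,\dots,K. \tag{3}
$$

### 3.2. The Schema

Given a class $\mathcal M$ of mechanisms satisfying (P1), the seller proceeds as follows.

1. Form $\mathcal P$ from the sample.
2. Assign each $M\in\mathcal M$ its worst-case revenue $\inf_{\mathbb Q\in\mathcal P}\operatorname{Rev}(M,\mathbb Q)$.
3. Return a mechanism $\hat M\in\mathcal M$ whose worst-case revenue is within $\epsilon/4$ of the supremum.

The region depends on the sample only through finitely many cell counts, so Step 3 raises no measurability issue.

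**Theorem 2.** *Let $B(\mathbb P)$ be any benchmark. Suppose that, for every sample and every $\mathbb P\in\mathcal P$,*

$$
\sup_{M\in\mathcal M}\ \inf_{\mathbb Q\in\mathcal P}\operatorname{Rev}(M,\mathbb Q)\ \ge\ B(\mathbb P)-\tfrac34\epsilon . \tag{4}
$$

*Then $\operatorname{Rev}(\hat M,\mathbb P^*)\ge B(\mathbb P^*)-\epsilon$ with probability at least $1-\delta$.*

**Remark 1.** A mechanism used to verify (4) may depend on $\mathbb P$, because it serves only as a comparison point in Step 3. It must, however, perform well for all $\mathbb Q\in\mathcal P$ simultaneously. The next two sections construct such mechanisms.

## 4. Auctions Built from Discounted Menus

In this section $n=1$. Let $\mathcal C$ be any nonempty class of menus that is closed under discounts. Let $\operatorname{OPT}_{\mathcal C}$ be the supremum of revenue over $\mathcal C$. For the class of all menus, $\operatorname{OPT}_{\mathcal C}=\operatorname{OPT}$.

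Suppose a type pays $z$ less than another type at distance $w$. A discount of order $w/z$ then moves the first type to an option that costs at least $z/2$ more. If the menu is optimal, this discount cannot be profitable, so such types have probability $O(w/z^2)$. Integrating this tail gives the mean-square regularity needed in Lemma 1a.

**Theorem 3.** *For every $\mathbb P\in\mathcal P$ and $s\in(0,1)$, there is a menu $M\in\mathcal C$ such that*

$$
\inf_{\mathbb Q\in\mathcal P}\operatorname{Rev}(M,\mathbb Q)\ \ge\ \operatorname{OPT}_{\mathcal C}(\mathbb P)-2s-\frac{2w_K}{s}-20K^{3/2}\sqrt\rho-\frac{16K\rho}{s}.
$$

**Corollary 1.** *There is an absolute constant $C$ with the following property. If*

$$
N\ge C\,\frac{d+\log(1/\delta)}{\epsilon^2}\,\log^3\frac2\epsilon ,
$$

*then the schema with $\mathcal M=\mathcal C$ and $K=\lceil2\log_2(8/\epsilon)\rceil$ returns an exactly truthful mechanism. With probability at least $1-\delta$, its revenue is at least $\operatorname{OPT}_{\mathcal C}(\mathbb P^*)-\epsilon$.*

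**Remark 2.** The menu in Theorem 3 is the $s$-discount of a nearly optimal menu for $\mathbb P$. Larger discounts appear only in the analysis, where their unprofitability bounds the fluctuation of payments.

## 5. Auctions Built from Resampled Reports

With several bidders, discounts may lead two bidders to demand the same item. We therefore keep the mechanism and perturb the reports it receives.

Fix $\mathbb P\in\mathcal P$ and a truthful mechanism $M=(q,p)$ with revenue function $R$. Define

$$
r_i(y)=\int R(y,x_{-i})\,d\mathbb P_{-i},\qquad \theta_k=\frac{w_K}{40\,w_k}\quad(0\le k<K),\qquad\theta=\sum_{k<K}\theta_k<\frac1{40}.
$$

Let $\nu_{ik}(x)$ be $\mathbb P_i$ conditioned on the level-$k$ cell containing $x$. If that cell has probability zero, let $\nu_{ik}(x)$ be the point mass at its center.

> **Algorithm 1. Resampling the report $x_i$**
>
> 1. Draw $Z_i\sim\nu_{iK}(x_i)$ and set $Y_i=Z_i$.
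> 2. Select level $k\in\{0,\dots,K-1\}$ with probability $\theta_k$. With probability $1-\theta$, select no level.
> 3. If level $k$ is selected, draw $Z_i'\sim\nu_{ik}(Z_i)$. Replace $Y_i$ by $Z_i'$ with probability $(r_i(Z_i')-r_i(Z_i))^+$.

The mechanism $M'$ runs Algorithm 1 independently for each bidder. It uses the lottery $q(Y)$ and charges bidder $i$ the amount $\min\{p_i(Y),\,v_i(x_i,q(Y))\}$.

Large fluctuations of $r_i$ within cells make the revenue sensitive to the distribution. They also make Step 3 profitable. The probabilities $\theta_k$ are chosen so that the second effect offsets the first.

**Theorem 4.** *The mechanism $M'$ is $4Kw_K$-truthful, and*

$$
\inf_{\mathbb Q\in\mathcal P}\operatorname{Rev}(M',\mathbb Q)\ \ge\ \operatorname{Rev}(M,\mathbb P)-2Kw_K-\frac{1700\,K\rho}{w_K}.
$$

**Corollary 2.** *There is an absolute constant $C$ with the following property. Let $0<\eta\le\epsilon$, and let $K$ be the least positive integer with $4Kw_K\le\eta$. If*

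$$
N\ge C\,\frac{d+\log(1/\delta)}{\epsilon\eta}\,\log^2\frac2\eta ,
$$

*then the schema over all $\eta$-truthful mechanisms achieves revenue at least $\operatorname{OPT}(\mathbb P^*)-\epsilon$ with probability at least $1-\delta$.*

**Remark 3.** Table 1 takes $\eta=\epsilon$. The incentive guarantee holds for every sample and every profile of types, in expectation over the mechanism's own randomness.

## 6. A Matching Lower Bound

Consider a seller with one unit that can be delivered in any of $m$ variants. Bidder $i$ values variant $j$ at $x_{ij}$. Condition (1) holds with $a_i$ equal to the indicator that $i$ wins. For $n=1$ this is the unit-demand buyer.

**Theorem 5.** *Let $n,m\ge1$ and $\epsilon\le10^{-3}$. Suppose a possibly randomized rule maps $N$ samples to an $\epsilon$-truthful mechanism in this setting. Suppose also that, for every product law $\mathbb P^*$, its revenue is at least $\operatorname{OPT}(\mathbb P^*)-\epsilon$ with probability at least $0.99$. Then*

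$$
N\ge\frac{d}{(25000\,\epsilon)^2}.
$$

**Remark 4.** The proof uses a distribution under which any subset of the $d$ prices can be lowered without changing the revenue. We certify optimality among all lotteries by summing incentive constraints, in the spirit of Cai et al. (2016). Small perturbations of the marginals then create $d$ separate testing problems, as in the single-parameter lower bounds of Guo et al. (2019).

## 7. Applications

### 7.1. A Unit-Demand Buyer

Suppose a buyer wants one of $m$ items and has independent values in $[0,1]$. By Corollary 1 and Theorem 5, learning an optimal menu of lotteries to within $\epsilon$ takes $\tilde\Theta(m/\epsilon^2)$ samples.

The upper bound also holds when the seller is restricted to item prices, or to menus with a prescribed maximum number of entries. Both classes are closed under discounts.

### 7.2. Additive and Constrained-Additive Bidders

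Suppose outcomes assign bundles $S_i$ with $\sum_i|S_i|\le\kappa$, subject to any further constraints that permit selling nothing. Bidder $i$ values her bundle at $\sum_{j\in S_i}x_{ij}$. Dividing values by $\kappa$ gives (1) with $a_i=|S_i|/\kappa$.

Hence $\tilde O(nm\kappa^2/\epsilon^2)$ samples suffice for error $\epsilon$ in the original units. Here $\kappa=m$ for additive bidders and $\kappa=\min(n,m)$ for matchings. The power of $\epsilon$ is optimal already for one bidder and one item. We make no claim that the power of $\kappa$ is optimal.

## 8. Conclusions

Under the normalization (1), the sample complexity of multi-item revenue maximization with independent values is $\tilde\Theta(d/\epsilon^2)$. Neither the complexity of optimal mechanisms nor the failure of revenue monotonicity costs more than logarithmic factors. The rate is attained by maximizing worst-case revenue over the confidence region of a multiscale test.

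These results concern samples and not running time. Optimal mechanism design is computationally hard even for a known distribution (Daskalakis et al. 2014). We have not determined the logarithmic factors. For several bidders, we obtain neither exact truthfulness nor a guarantee against the larger Bayesian incentive compatible benchmark.

## Appendix: Omitted Proofs

### A.1. Proof of Lemma 1

Let $\phi$ and $\psi$ be the square roots of the densities of $\mathbb P$ and $\mathbb Q$ with respect to a common measure. Part a follows from the identity

$$
\psi^2-\phi^2=2\phi(\psi-\phi)+(\psi-\phi)^2 \tag{5}
$$

and the Cauchy–Schwarz inequality. Part b follows from $\psi^2\le2\phi^2+2(\psi-\phi)^2$.

For part c, write $\phi=\bigotimes_i\phi_i$ and $\psi=\bigotimes_i\psi_i$. Put $\zeta_i=\psi_i-\phi_i$, $s_i=\|\zeta_i\|_2^2$ and $S=\sum_is_i$. Apply (5) to the joint laws and to each pair of marginals. The joint quadratic term lies in $[0,S]$, and so does the sum of the marginal quadratic terms. The quantity to be bounded is therefore at most $2|\langle f\phi,e\rangle|+S$, where

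$$
e=\psi-\phi-\sum_i\phi_{<i}\otimes\zeta_i\otimes\phi_{>i}=\sum_i(\psi_{<i}-\phi_{<i})\otimes\zeta_i\otimes\phi_{>i}.
$$

Since $\langle\zeta_i,\phi_i\rangle=-s_i/2$, we can write $\zeta_i=\zeta_i^\perp-\frac{s_i}2\phi_i$ with $\zeta_i^\perp\perp\phi_i$. Also $\|\psi_{<i}-\phi_{<i}\|_2^2\le\min(S,2)$.

The terms of $e$ containing $\zeta_i^\perp$ are mutually orthogonal. Indeed, for $i<l$, their $l$-th factors are $\phi_l$ and $\zeta_l^\perp$. Their sum thus has squared norm at most $\sum_iSs_i=S^2$. The remaining terms have total norm at most $S/\sqrt2$. Since $\|f\phi\|_2\le1$, the bound is $2(1+1/\sqrt2)S+S\le5S$. ∎

### A.2. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* The samples of the $d$ coordinates are independent. Apply (2) with $t=N/2$ and then Markov's inequality. The probability that $\mathbb P^*$ fails the level-$k$ test is at most

$$
2^{d2^k}e^{-2^k(d+\log(1/\delta))}\le(2/e)^{2^k}\delta .
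$$

The first claim follows because $\sum_{k\ge1}(2/e)^{2^k}<1$.

For the second claim, the triangle inequality gives

$$
H_k^2(\mathbb P_{ij},\mathbb Q_{ij})\le2D_k(\hat{\mathbb P}_{ij}\|\mathbb P_{ij})+2D_k(\hat{\mathbb P}_{ij}\|\mathbb Q_{ij}).
$$

Sum over $i,j$ and use subadditivity. ∎

*Proof of Theorem 2.* On the event $\mathbb P^*\in\mathcal P$, Step 3 and (4) give

$$
\operatorname{Rev}(\hat M,\mathbb P^*)\ge\inf_{\mathbb Q\in\mathcal P}\operatorname{Rev}(\hat M,\mathbb Q)\ge B(\mathbb P^*)-\tfrac34\epsilon-\tfrac14\epsilon .
$$

By Theorem 1, this event has probability at least $1-\delta$. ∎

### A.3. Proofs of Theorem 3 and Corollary 1

*Proof of Theorem 3.* Choose a menu in $\mathcal C$ whose choice rule $(q(x),p(x))$ satisfies $\mathbb E^{\mathbb P}p\ge\operatorname{OPT}_{\mathcal C}(\mathbb P)-s$. For $t>0$, define

$$
f_t(x)=\sup_y\Big\{p(y)-\frac2t\|x-y\|\Big\}.
$$

This function is $(2/t)$-Lipschitz and nondecreasing in $t$, and $p\le f_t\le1$.

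**Step 1: discounts.** Let $t<1$. Suppose that, under the $t$-discount, type $x$ chooses the option whose original form is $(q',p')$. For every $y$,

$$
\begin{aligned}
v(x,q')-(1-t)p'&\ge v(x,q(y))-(1-t)p(y),\\
v(y,q(y))-p(y)&\ge v(y,q')-p'.
\end{aligned}
$$

Adding these inequalities and using (1) gives $t(p'-p(y))\ge-2\|x-y\|$. Hence $p'\ge f_t(x)$. The $t$-discount therefore collects at least $(1-t)f_t(x)\ge f_t(x)-t$ from type $x$.

The discounted menu belongs to $\mathcal C$, so $\mathbb E^{\mathbb P}f_t-t\le\mathbb E^{\mathbb P}p+s$. Consequently,

$$
\mathbb E^{\mathbb P}[f_t-p]\le2t\qquad\text{for all }t\ge s. \tag{6}
$$

For $t\ge1$ this bound is trivial.

**Step 2: fluctuations at one level.** Let $u_k(x)$ be the supremum of $f_s$ over the level-$k$ cell containing $x$. For $1\le k\le K$, put $g_k=u_{k-1}-u_k$. Then $g_k$ is constant on level-$k$ cells, and

$$
0\le g_k\le\min\{1,\ 4w_k/s\}. \tag{7}
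$$

For $t\ge s$ we have $u_{k-1}\le f_t+4w_k/t$ and $u_k\ge p$. Therefore $g_k\le f_t-p+4w_k/t$.

Given $0<z<4w_k/s$, take $t=8w_k/z$, which exceeds $s$. By Markov's inequality and (6),

$$
\mathbb P(g_k>z)\le\mathbb P(f_t-p>z/2)\le\frac{4t}z=\frac{32w_k}{z^2}.
$$

By (7), the final bound also holds for all larger $z$. Thus

$$
\mathbb E^{\mathbb P}g_k^2=\int_0^12z\,\mathbb P(g_k>z)\,dz\le w_k+\int_{\sqrt{w_k}}^1\frac{64w_k}z\,dz=w_k(1+32k\log2)\le24Kw_k. \tag{8}
$$

**Step 3: summing over levels.** Let $\mathbb Q\in\mathcal P$. Apply Lemma 1a to the laws induced on level-$k$ cells. By (3), (7) and (8),

$$
|\mathbb E^{\mathbb Q}g_k-\mathbb E^{\mathbb P}g_k|\le2\sqrt{\frac{4\rho}{w_k}}\sqrt{24Kw_k}+\frac{4\rho}{w_k}\cdot\frac{4w_k}s\le20\sqrt{K\rho}+\frac{16\rho}s .
$$

Now $u_K=u_0-\sum_kg_k$, where $u_0$ is constant. Moreover $f_s\le u_K\le f_s+2w_K/s$. It follows that

$$
\mathbb E^{\mathbb Q}f_s\ge\mathbb E^{\mathbb P}f_s-\frac{2w_K}s-20K^{3/2}\sqrt\rho-\frac{16K\rho}s .
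$$

Let $M$ be the $s$-discount of the chosen menu. Step 1 gives $\operatorname{Rev}(M,\mathbb Q)\ge\mathbb E^{\mathbb Q}f_s-s$. Since $\mathbb E^{\mathbb P}f_s\ge\mathbb E^{\mathbb P}p\ge\operatorname{OPT}_{\mathcal C}(\mathbb P)-s$, the theorem follows. ∎

*Proof of Corollary 1.* Take $s=\epsilon/8$. Then $w_K\le s^2$, so $2s+2w_K/s\le\epsilon/2$. For $C$ large enough, $\rho\le\epsilon^2/(25600K^3)$. Each of the other two error terms in Theorem 3 is then at most $\epsilon/8$. Thus (4) holds, and Theorem 2 applies. ∎

### A.4. Proofs of Theorem 4 and Corollary 2

*Proof of Theorem 4.* Let $W_i=w_k$ if Algorithm 1 makes a replacement at level $k$, and let $W_i=0$ otherwise. For every report $x_i$,

$$
\|Y_i-x_i\|\le w_K+W_i,\qquad\mathbb E\|Y_i-x_i\|\le\tau:=w_K(1+K/40). \tag{9}
$$

The mechanism $M'$ is individually rational by construction. Its charge to bidder $i$ equals $p_i(Y)$ minus a nonnegative refund. By (1) and the individual rationality of $M$, this refund is at most

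$$
a_i(q(Y))\,\|Y_i-x_i\|. \tag{10}
$$

**Step 1: incentives.** Condition on $Y_{-i}$, whose law does not depend on bidder $i$'s report. Let $U(y)$ be the truthful utility of type $y$ in $M$ against $Y_{-i}$. Truthfulness and (1) imply that $U$ is 1-Lipschitz.

A truthful report in $M'$ gives type $x_i$ expected utility at least $\mathbb E\,U(Y_i)-\tau\ge U(x_i)-2\tau$. Any report gives her at most $U(x_i)$ before the refund, because $M$ is truthful. By (9) and (10), the expected refund for any report is at most $\tau$. Hence $M'$ is $3\tau$-truthful, and $3\tau\le4Kw_K$.

**Step 2: the law of a resampled report.** Fix $\mathbb Q\in\mathcal P$ and put $h_{ik}=H_k(\mathbb P_i,\mathbb Q_i)$. Define

$$
\bar r_{ik}(x)=\int r_i\,d\nu_{ik}(x),\qquad V_{ik}=\mathbb E^{\mathbb P_i}(r_i-\bar r_{ik})^2,\qquad G_i=\sum_{k<K}\theta_kV_{ik}.
$$

When the report has law $\mathbb Q_i$, let $\tilde{\mathbb Q}_i$ and $\mathbb Q_i^+$ be the laws of $Z_i$ and $Y_i$. When the report has law $\mathbb P_i$, so does $Z_i$, and we denote the law of $Y_i$ by $\mathbb P_i^+$. Computing cell by cell gives $H(\tilde{\mathbb Q}_i,\mathbb P_i)=h_{iK}$.

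Suppose $Z_i\sim\mathbb P_i$. Replacements at level $k$ bring mass into a point $y$ with $\mathbb P_i$-density

$$
\theta_k\int(r_i(y)-r_i)^+\,d\nu_{ik}(y)\ \le\ \theta_k. \tag{11}
$$

They remove mass from $y$ with density $\theta_k\int(r_i-r_i(y))^+\,d\nu_{ik}(y)$. Subtracting,

$$
\frac{d\mathbb P_i^+}{d\mathbb P_i}=1+\xi_i,\qquad\xi_i=\sum_{k<K}\theta_k(r_i-\bar r_{ik}),\qquad|\xi_i|\le\theta. \tag{12}
$$

By Cauchy–Schwarz, $H^2(\mathbb P_i^+,\mathbb P_i)\le\mathbb E^{\mathbb P_i}\xi_i^2\le\theta G_i$. Steps 2 and 3 of Algorithm 1 form a Markov kernel, so $H(\mathbb Q_i^+,\mathbb P_i^+)\le h_{iK}$. Therefore

$$
H^2(\mathbb Q_i^+,\mathbb P_i)\le2h_{iK}^2+2\theta G_i. \tag{13}
$$

**Step 3: the gain from replacement.** Given $Z_i=z$, the expectation of $r_i(Y_i)-r_i(Z_i)$ is

$$
\Gamma_i(z)=\sum_{k<K}\theta_k\int\big((r_i-r_i(z))^+\big)^2\,d\nu_{ik}(z)\ \in[0,\theta].
$$

For two independent draws $Z,Z'$ from a common law, $\mathbb E((r_i(Z')-r_i(Z))^+)^2=\operatorname{Var}r_i(Z)$. Applying this in each cell gives $\mathbb E^{\mathbb P_i}\Gamma_i=G_i$. Lemma 1b, with the two laws interchanged, yields

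$$
\mathbb E^{\mathbb Q_i^+}r_i-\mathbb E^{\tilde{\mathbb Q}_i}r_i=\mathbb E^{\tilde{\mathbb Q}_i}\Gamma_i\ge\tfrac12G_i-\theta h_{iK}^2. \tag{14}
$$

**Step 4: the statistical loss.** We have $\mathbb E^{\tilde{\mathbb Q}_i}r_i=\mathbb E^{\mathbb Q_i}\bar r_{iK}$ and $\mathbb E^{\mathbb P_i}r_i=\mathbb E^{\mathbb P_i}\bar r_{iK}$, and $\bar r_{i0}$ is constant.

The increment $\bar r_{ik}-\bar r_{i,k-1}$ is constant on level-$k$ cells and bounded by 1 in absolute value. Its second moment under $\mathbb P_i$ is $V_{i,k-1}-V_{ik}\le V_{i,k-1}$. Lemma 1a and the arithmetic–geometric mean inequality give

$$
\big|\mathbb E^{\tilde{\mathbb Q}_i}r_i-\mathbb E^{\mathbb P_i}r_i\big|\le\sum_{k=1}^K\Big(2h_{ik}\sqrt{V_{i,k-1}}+h_{ik}^2\Big)\le\tfrac14G_i+\sum_{k=1}^K\frac{5h_{ik}^2}{\theta_{k-1}}. \tag{15}
$$

**Step 5: combining the bidders.** Apply Lemma 1c to $R$ and the laws $\mathbb P$ and $\mathbb Q^+=\bigotimes_i\mathbb Q_i^+$. By (13)–(15),

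$$
\mathbb E^{\mathbb Q^+}R-\mathbb E^{\mathbb P}R\ge\Big(\frac14-10\theta\Big)\sum_iG_i-11\sum_ih_{iK}^2-\sum_{k=1}^K\frac5{\theta_{k-1}}\sum_ih_{ik}^2 .
$$

The first term is nonnegative. Using (3) and $\theta_{k-1}=w_K/(80w_k)$, we obtain

$$
\mathbb E^{\mathbb Q^+}R\ge\operatorname{Rev}(M,\mathbb P)-(1600K+44)\,\rho/w_K. \tag{16}
$$

**Step 6: refunds.** By (9) and (10), the total refund is at most $w_K+\Lambda$, where $\Lambda=\sum_ia_i(q(Y))W_i\in[0,1]$.

Suppose first that $Z\sim\mathbb P$. Independence across bidders, (11) and (12) imply

$$
\mathbb E[W_i\mid Y]=\mathbb E[W_i\mid Y_i]\le\frac{\sum_{k<K}\theta_kw_k}{1-\theta}\le\frac{Kw_K}{39}.
$$

Since $\sum_ia_i\le1$, it follows that $\mathbb E\Lambda\le Kw_K/39$.

Now apply Lemma 1b to the function $z\mapsto\mathbb E[\Lambda\mid Z=z]$, which Algorithm 1 defines for every $z$. By (3), when $Z\sim\bigotimes_i\tilde{\mathbb Q}_i$, the expected total refund is at most

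$$
w_K+\frac{2Kw_K}{39}+\frac{8\rho}{w_K}.
$$

Subtracting this from (16) proves the theorem. ∎

*Proof of Corollary 2.* By Theorem 4, $M'$ is $\eta$-truthful. Also $2Kw_K\le\epsilon/2$. Minimality of $K$ gives $w_K\ge\eta/(8K)$ and $K=O(\log(2/\eta))$. The remaining error term is thus at most $13600K^2\rho/\eta$, which is at most $\epsilon/4$ for $C$ large enough. Taking the supremum over truthful $M$ verifies (4), and Theorem 2 applies. ∎

### A.5. Proof of Theorem 5

Set

$$
\beta=\frac1{4d},\qquad\gamma=500\,\epsilon\le\frac12,\qquad\Delta=\frac{(1-\beta)^m}2\in\Big[\frac38,\frac12\Big],\qquad b=\frac12+\Delta .
$$

For $\sigma\in[-1,1]^d$, define a product law $\mathbb P_\sigma$ by

$$
x_{ij}=\begin{cases}b\ \ (\text{high})&\text{with probability }\beta,\\ \tfrac12\ \ (\text{low})&\text{with probability }\beta(1-\beta)(1+\gamma\sigma_{ij}),\\ 0&\text{otherwise.}\end{cases}
$$

Call a bidder *high* if she has a high coordinate. Let $R_0=b\,(1-(1-\beta)^d)$, which is $b$ times the probability that some bidder is high.

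**Step 1: every $\epsilon$-truthful mechanism earns at most $R_0+\epsilon/4$ under $\mathbb P_0$.** Fix $i$ and $x_{-i}$. For a nonempty set $S$ of variants, let $y_S$ be the probability that the report $\frac12\mathbf 1_S$ receives a variant in $S$. By individual rationality, this type pays at most $y_S/2$. The zero type pays nothing.

A type whose set of high coordinates is $S$ obtains utility at least $\Delta y_S$ by reporting $\frac12\mathbf 1_S$. She therefore pays at most $b\,a_i(q(x))-\Delta y_S+\epsilon$.

Under $\mathbb P_0$, each coordinate is zero with probability $(1-\beta)^2$. Hence

$$
\mathbb P_0\big(x_i=\tfrac12\mathbf 1_S\big)=(1-\beta)^m\,\mathbb P_0(\text{the set of high coordinates of }x_i\text{ is }S).
$$

By the choice of $\Delta$, the terms in $y_S$ cancel in expectation. This leaves

$$
\mathbb E\,p_i\le b\,\mathbb E\big[a_i(q(x))\,\mathbf 1\{i\text{ is high}\}\big]+\epsilon m\beta .
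$$

Summing over $i$ proves the claim.

**Step 2: a mechanism for $\mathbb P_\sigma$.** Let $\sigma\in\{-1,1\}^d$. Put $L_i=\{j:\sigma_{ij}=1\}$ and $\ell=\sum_i|L_i|$. Call bidder $i$ *eligible* if she is not high and has a low coordinate in $L_i$. Offer bidder $i$ the first applicable menu below:

1. Nothing, if another report lies outside $\{0,\frac12,b\}^m$ or an earlier bidder is high.
2. Every variant at price $b$, if a later bidder is high or an earlier bidder is eligible.
3. The variants in $L_i$ at price $\frac12$ and the others at price $b$.

She may always decline, and ties go to the highest price. Her menu does not depend on her own report, so the mechanism is truthful.

At most one bidder buys. If some report lies outside the grid, every other bidder is offered nothing. Otherwise the only buyer is the first high bidder or, if there is none, the first eligible bidder.

On the grid, the revenue equals

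$$
b\,\mathbf 1\{\text{some bidder is high}\}+\sum_i\mathbf 1\{i\text{ has menu 3}\}\Big(\tfrac12\mathbf 1\{i\text{ is eligible}\}-\Delta\,\mathbf 1\{i\text{ has a high coordinate in }L_i\}\Big).
$$

The expression in parentheses is independent of bidder $i$'s menu. Its expectation is

$$
\Delta\big[(1-\beta)^{|L_i|}-(1-\beta-\beta\gamma)^{|L_i|}\big]\ge\frac38\cdot\frac58\,|L_i|\beta\gamma .
$$

Bidder $i$ has menu 3 whenever all other bidders' values are zero. This event has probability at least $1-\frac52d\beta=\frac38$. Therefore

$$
\operatorname{OPT}(\mathbb P_\sigma)\ge R_0+\frac{45}{2048}\cdot\frac{\gamma\ell}d\ge R_0+\frac{\gamma\ell}{46\,d}. \tag{17}
$$

**Step 3: a successful rule must adapt to $\sigma$.** Draw $\sigma$ uniformly from $\{-1,1\}^d$. Let $\hat M$ be the output of the rule on $N$ samples from $\mathbb P_\sigma$, and put

$$
X=\operatorname{Rev}(\hat M,\mathbb P_\sigma)-\operatorname{Rev}(\hat M,\mathbb P_0).
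$$

For any $\sigma'\in[-1,1]^d$, the total variation distance between $\mathbb P_{\sigma'}$ and $\mathbb P_0$ is at most $\beta\gamma\sum_{i,j}|\sigma'_{ij}|$. In particular, $X\ge-\gamma/4$ always.

When the rule succeeds, Step 1 and (17) give $X\ge\gamma\ell/(46d)-\frac54\epsilon$. Since $\mathbb E\ell=d/2$ and the rule fails with probability at most $0.01$,

$$
\mathbb EX\ge\frac\gamma{92}-\frac\gamma{400}-\frac1{100}\Big(\frac\gamma4+\frac\gamma{46}\Big)\ge\frac\gamma{200}. \tag{18}
$$

**Step 4: few samples reveal little about $\sigma$.** Given the sample and the rule's randomness, the $\sigma_{ij}$ are independent. Let $\bar\sigma$ be their conditional mean. Revenue under $\mathbb P_\sigma$ is affine in each $\sigma_{ij}$, so

$$
\mathbb EX=\mathbb E\big[\operatorname{Rev}(\hat M,\mathbb P_{\bar\sigma})-\operatorname{Rev}(\hat M,\mathbb P_0)\big]\le\beta\gamma\sum_{i,j}\mathbb E|\bar\sigma_{ij}|.
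$$

The quantity $\mathbb E|\bar\sigma_{ij}|$ is the total variation distance between the laws of the $N$ observations of coordinate $(i,j)$ under $\sigma_{ij}=1$ and under $\sigma_{ij}=-1$.

For one observation, the low atom contributes at most $2\beta\gamma^2$ to the squared Hellinger distance. The zero atom has mass at least $3/8$ under both laws and contributes at most $\frac83\beta^2\gamma^2$. The sum is at most $\gamma^2/d$. By subadditivity, $\mathbb E|\bar\sigma_{ij}|\le\gamma\sqrt{N/d}$, and hence

$$
\mathbb EX\le\frac{\gamma^2}4\sqrt{N/d}.
$$

Comparing with (18) gives $N\ge d/(50\gamma)^2=d/(25000\,\epsilon)^2$. ∎
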